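\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{Th}{Theorem}[section]
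\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Th]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Th]{Remark}

\begin{document}
\title[Class groups in anticyclotomic towers]{A sharp criterion for the growth of $p$-parts of class groups in anticyclotomic $\ZZ_q$-extensions with $p\neq q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field of degree $2d$, let $F/K$ be a finite abelian extension, and let $p\ne q$ be arbitrary primes. We consider the anticyclotomic $\ZZ_q$-extension of $F$ attached to a degree one prime above $q$.\newline
(1) The $p$-class groups of the layers always have bounded exponent.\newline
(2) If $F/K$ is tame at the non-split primes above $p$, they stabilize if and only if at most $d$ infinitely decomposed primes of $K$ have ramification index divisible by $p$.\newline
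(3) If moreover $p^2\nmid[F:K]$, we determine their growth exactly.
\end{abstract}
\maketitle

\section{Introduction}

In a $\ZZ_q$-extension of a number field, the power of $q$ dividing the class numbers of the layers is governed by Iwasawa's formula. No general formula is known for a prime $p\neq q$. L.~C.~Washington \cite{Was} showed that the power of $p$ is bounded in the cyclotomic $\ZZ_q$-extension of an abelian field. J.~Lamplugh \cite{Lam} obtained the analogue for towers ramified at one split prime of an imaginary quadratic field $K$.

D.~Kundu and A.~Lei \cite[Theorem~A]{KL} treated the anticyclotomic tower over a ray class field $F$ of conductor $\mathfrak rq$. They assume that $K$ has class number one, that $p,q\ge5$ split in $K$, that $\mathfrak r$ is a product of split primes prime to $pq$, and that $p\nmid[F:K]$. Some hypothesis on $F$ is needed, because inert primes split completely in the tower and genus theory can then force growth, as in \cite{Iwa}. In this article we locate the point at which growth begins, over any CM field.

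Let $k$ be a totally real field of degree $d$ and $K/k$ a CM quadratic extension. A prime of $K$ is called \emph{split} or \emph{non-split} according to its behaviour over $k$. Non-split primes are identified with the primes of $k$ below them. Fix a prime $\fq$ of $k$ with $k_\fq=\QQ_q$. The ring class fields of $K$ of $\fq$-power conductor contain a unique $\ZZ_q$-extension $K_\infty/K$; put $\Gamma=\Gal(K_\infty/K)$. Non-split primes other than $\fq$ split completely in $K_\infty$, and all other primes are finitely decomposed.

\begin{lthm}\label{thmA}
Let $p\ne q$ be any prime and $F/K$ any finite abelian extension. Let $F_n$ be the layer of degree $q^n$ in $FK_\infty/F$, with class number $h(F_n)$ and $p$-class group $A_n$. Let $\cR$ be the set of non-split primes $v\ne\fq$ whose ramification index in $F/K$ is divisible by $p$.
\begin{enumerate}
\item The exponent of $A_n$ is bounded, and $\ord_p h(F_n)=O(q^n)$.
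\item Suppose that no prime in $\cR$ divides $p$. Then $\ord_p h(F_n)$ is eventually constant if and only if $|\cR|\le d$. Otherwise it is at least $(|\cR|-d)q^n-O(1)$.
\item Suppose in addition that $p^2\nmid[F:K]$. Then there is an $N$ such that for all $n\ge N$,
\[
A_n\simeq A_N\oplus(\ZZ/p\ZZ)^{\beta(q^n-q^N)},\qquad \beta=\sum_\psi\max(r_\psi-d,0).
\]
Here $\psi$ runs over the characters of $\Gal(F/K)$ of order prime to $p$, and $r_\psi$ is the number of $v\in\cR$ whose decomposition group lies in $\ker\psi$.
\end{enumerate}
\end{lthm}

In the setting of \cite[Theorem~A]{KL} one has $d=1$, and either of the hypotheses on $\mathfrak r$ and on $[F:K]$ already gives $\cR=\emptyset$. The hypothesis in (2) cannot be omitted (Remark~\ref{rem:wild}). We do not determine the exact growth when $p^2\mid[F:K]$ and $|\cR|>d$, and our method does not reach primes $\fq$ of higher degree.

The proof in \cite{KL} relies on H.~Hida's theorem \cite{Hid07} that all but finitely many anticyclotomic $L$-values are non-zero modulo $p$. A gap has been found in the proof of that theorem, and Hida's repair gives only infinitely many; see \cite[\S1.1]{BHTY}. The stronger statement is proved for self-dual characters in \cite{BHKO,BHTY}. We use neither these results nor a main conjecture.

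Theorem~\ref{thmA} is deduced from the following statement. We write $\FF=\overline{\FF}_p$, and ``almost all $\chi$'' means all but finitely many finite-order characters of $\Gamma$.

\begin{lthm}\label{thmB}
Let $\psi:G_K\to\FF^\times$ be a character. Let $\Sigma$ and $S_0$ be disjoint finite sets of non-split primes other than $\fq$. Assume that $|\Sigma|\le d$ and that no prime in $\Sigma$ divides $p$. For each $v\in S_0$, assume that $\psi_v=1$ and choose a non-zero $\lambda_v\in\Hom(G_{K_v},\FF_p)$.

Then for almost all $\chi$, there is no non-zero class in $H^1(K,\FF(\psi\chi))$ which is unramified outside $\Sigma\cup S_0$ and restricts to a multiple of $\lambda_v$ at each $v\in S_0$.
\end{lthm}

Heegner classes at an Eisenstein prime take the place of elliptic units. In \S\ref{S:Ihara} we prove a form of Ihara's lemma which allows Eisenstein classes. We use it in \S\ref{S:forms} to find Hilbert cusp forms which are Steinberg at $d-1$ primes of $\Sigma$ and whose Galois representations converge to a reducible one. In \S\ref{S:CV} we deduce a non-vanishing statement from a theorem of C.~Cornut and V.~Vatsal. In \S\ref{S:Heegner} we project Heegner classes to one of the two limiting characters and apply Kolyvagin's method \cite{Kol} twice: first to identify that character, then to prove Theorem~\ref{thmB}. The identification is inspired by \cite{Vat05}, where anticyclotomic class numbers are used to restrict the unramified covers of modular curves. Theorem~\ref{thmA} is proved in \S\ref{S:class}.

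Throughout, a hat denotes finite ad\`eles, $\eps$ is the $p$-adic cyclotomic character, $\omega$ is its reduction, and $c$ is a complex conjugation. The Artin map $\rec$ sends uniformizers to arithmetic Frobenius elements. We use it to identify Galois characters with id\`ele class characters.

\section{Ihara's lemma for Shimura curves}\label{S:Ihara}

Let $B$ be a quaternion algebra over $k$ split at exactly one real place. Let $X=\varprojlim X_U$ be its tower of Shimura curves, compactified if $B=M_2(\QQ)$, with the right action of $\wh B^\times$. Components, paths and homology are geometric and \'etale, and $H_1(X)=\varprojlim H_1(X_U,\ZZ_p)$. When $K\subset B$, we have CM points $[g]$ for $g\in K^\times\backslash\wh B^\times$. The canonical model is normalized by $\rec(t)[g]=[tg]$ for $t\in\wh K^\times$.

Let $v\nmid p$ be a prime at which $B$ splits, and put $X^{(v)}=X/\GL_2(\cO_v)$. On components, $X\to X^{(v)}$ has Galois group $\SL_2(\cO_v)$, which has no quotient of order $p$. Hence
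\begin{equation}\label{eq:onto}
H_1(X)\to H_1(X^{(v)})\quad\text{is surjective.}
\end{equation}
Let $h_v=\diag(\varpi_v,1)$. Let $T_v$ and $S_v$ be the Hecke operators of $h_v$ and $\varpi_v$, and let $\pr_1,\pr_2:X_{U_0(v)}\to X_U$ be the degeneracy maps. We recall the following facts for neat $U$ with $U_v$ maximal; see \cite{Car1} and \cite[\S3]{CV}.
\begin{enumerate}
\item[(S1)] $X_U$ has good reduction at $v$. Its supersingular points are $D^\times\backslash\wh D^\times/U^v\cO_{D_v}^\times$, where $D$ is the totally definite algebra ramified at $v$ and at the finite primes where $B$ is. Components are given by the reduced norm. The Frobenius $\Fr$ acts on these points as a uniformizer of $D_v$, so $\Fr^2=S_v$ on them.
\item[(S2)] The special fibre of $X_{U_0(v)}$ consists of two copies of that of $X_U$, with each supersingular point $x$ of the second glued to $\Fr\,x$ in the first. On the two copies, $\pr_1=(\mathrm{id},\Fr)$ and $\pr_2=(\Fr,S_v)$.
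\item[(S3)] Suppose $K\subset B$ and $v$ is non-split. One can embed $K$ in $D$ and identify $\wh B^v=\wh D^v$ over $K$ so that $[g]$ reduces to the point with component $g^v$ away from $v$ and with reduced norm of valuation $\ord_v\det g_v$ at $v$.
\end{enumerate}

\begin{Defi}
Let $W$ be a finite abelian $p$-group and $u:H_1(X^{(v)})\to W$ a continuous homomorphism with $u\circ\Fr^2=u\circ S_v$. For supersingular points $x,x'$ on one component, choose a path $\delta$ from $x$ to $x'$ and set
\[
\Phi_u(x'-x)=u(S_v^{-1}\Fr^2\delta-\delta).
\]
This does not depend on $\delta$.
\end{Defi}

The first part of the next lemma goes back to Y.~Ihara \cite{Iha}.

\begin{Lemma}\label{lem:Phi}
\begin{enumerate}
\item Suppose that $u$ is defined on $H_1(X_U)$ and satisfies $u\circ\Fr^2=u\circ S_v$ there. If $\Phi_u=0$, then $u\circ\Fr\circ\pr_1=u\circ\pr_2$.
\item If $\Phi_u\ne0$ and $B$ splits at $v'\neq v$, then for some $\varsigma\in\SL_2(k_{v'})$ the function $x\mapsto\Phi_u(x\varsigma-x)$ is non-constant on some component.
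\end{enumerate}
\end{Lemma}

\begin{proof}
(1) It suffices to work on the special fibre. By (S2), the two sides agree on loops inside either copy. The remaining generators of the homology are the loops formed by $\Fr\,\delta$ in the first copy and $-\delta$ in the second. Such a loop is sent to $0$ by $\pr_1$ and to $\Fr^2\delta-S_v\delta$ by $\pr_2$, and $u$ kills the latter.

(2) Otherwise, on each component the constant value is a homomorphism in $\varsigma$, hence zero. By strong approximation for $D$, the orbit $x\,\SL_2(k_{v'})$ is dense among the supersingular points of its component. So $\Phi_u=0$.
\end{proof}

The versions of Ihara's lemma in \cite{DT,MS} exclude Eisenstein classes. We shall use the following case of a theorem of G.~Prasad and A.~Rapinchuk \cite[Theorem~B]{PR}. Let $\mathcal S$ be a set of primes split in $B$ which contains all but finitely many of the primes that split completely in some finite extension of $k$. Then every finite-index subgroup of an $\mathcal S$-arithmetic subgroup of the norm one group $B^1$ is a congruence subgroup. (Their hypothesis, the Margulis--Platonov conjecture, is known for quaternion algebras.)

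\begin{Th}\label{thm:Ihara}
A continuous homomorphism $u:H_1(X)\to W$ which is invariant under $\SL_2(k_v)$ is zero.
\end{Th}

\begin{proof}
Lift $u$ to $H^1(X_U,W)$ with $U$ neat. Let $\mathcal S$ consist of the primes $\ell\nmid pv$, prime to the level and to the discriminant of $B$, such that $\Fr_\ell$ acts trivially on $H^1(X_U,W)$ and $S_\ell$ acts trivially on $X_U$. This set is of the kind just described.

Let $\ell\in\mathcal S$. By \eqref{eq:onto}, $u$ is $\SL_2(k_v)$-invariant on $X^{(\ell)}$. So the function $\Phi_u$ formed at $\ell$ satisfies $\Phi_u(x'\varsigma-x\varsigma)=\Phi_u(x'-x)$ for $\varsigma\in\SL_2(k_v)$. Lemma~\ref{lem:Phi} gives first $\Phi_u=0$, and then $u\circ\pr_1=u\circ\pr_2$ on $X_{U_0(\ell)}$.

By complex uniformization, $u$ defines homomorphisms $u_g:B^1\cap gUg^{-1}\to W$ for $g\in\wh B^\times$. We have shown that $u_g$ and $u_{gh_\ell}$ agree on the intersection of their domains. Fix $g$ and a finite subset $\mathcal S'\subset\mathcal S$. The $\mathcal S'$-arithmetic group obtained from $B^1\cap gUg^{-1}$ acts on the product of the trees at $\mathcal S'$. By strong approximation, a product of edges is a strict fundamental domain. The group is therefore the amalgam of the vertex stabilizers along the edge stabilizers, and $u_g$ extends to it, compatibly as $\mathcal S'$ grows.

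By the theorem of Prasad and Rapinchuk, $u_g$ vanishes on a congruence subgroup. Hence $u$ vanishes at a deeper level of the tower.
\end{proof}

\begin{Cor}\label{cor:Ihara}
If $u:H_1(X^{(v)})\to W$ is non-zero and $u\circ\Fr^2=u\circ S_v$, then $\Phi_u\ne0$.
\end{Cor}

\begin{proof}
Otherwise, by Lemma~\ref{lem:Phi}(1), $u\circ\Fr$ is invariant under $\GL_2(\cO_v)$ and under its conjugate by $h_v$, hence under $\SL_2(k_v)$. Now apply Theorem~\ref{thm:Ihara} and \eqref{eq:onto}.
\end{proof}

\section{Finding auxiliary Hilbert modular forms}\label{S:forms}

Let $f$ be a Hilbert cuspidal newform of even parallel weight $w$ and character $\phi$. We write $V(f)$ for the twist by $\eps^{1-w/2}$ of its $p$-adic Galois representation, so that $\det V(f)=\phi\eps$. For $r\nmid p$ we normalize $T_r$ to have eigenvalue $\tr(\Fr_r\mid V(f))$. The corresponding coefficient system on a quaternion algebra is
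\[
\cV_w=\bigotimes_{k\hookrightarrow\overline\QQ_p}\bigl(\mathrm{Sym}^{w-2}\otimes{\det}^{1-w/2}\bigr).
\]
From now on, $w$ runs through a subsequence of $(j!)_j$, so that $\eps^{w/2}\to1$. We write $\cO$ for the ring of integers of a sufficiently large finite extension of $\QQ_p$, and $\varpi$ for a uniformizer.

\begin{Prop}\label{prop:forms}
Let $\phi\ne1$ be a totally even finite-order character of $G_k$, of conductor $\mathfrak f$. Let $\Sigma_0$ be a set of at most $d-1$ primes $v\nmid p$ with $\phi_v=1$, and let $\fl\notin\Sigma_0$ be another such prime. Along a subsequence of weights there are cuspidal newforms $f_w$ of character $\phi$, with eigenvalues in a fixed $\cO$, such that:
\begin{enumerate}
\item[(a)] $f_w$ is ordinary at all primes above $p$, and Steinberg (untwisted) at all $v\in\Sigma_0$;
\item[(b)] its conductor is $\mathfrak f\prod_{v\in\Sigma_0}v$ times a bounded power of $\fl$;
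\item[(c)] $\tr V(f_w)\to\phi+\eps$ uniformly on $G_k$.
\end{enumerate}
\end{Prop}

\begin{Lemma}\label{lem:approx}
Let $M_w$ be Hecke-stable $\cO$-lattices in which only ordinary cusp forms of weight $w$ and bounded conductor occur. Suppose there are primitive $x_w\in M_w$ and integers $j_w\to\infty$ such that $(T_r-\phi(r)-Nr)x_w\in\varpi^{j_w}M_w$ for all $r$ outside a fixed finite set. Then there are newforms $f_w$ occurring in $M_w$ which satisfy \textup{(c)}, have eigenvalues in a fixed finite extension of $\QQ_p$, and have character $\phi$ for large $w$.
\end{Lemma}

\begin{proof}
By Hida theory \cite{Hid88,Wil}, the number $R$ of newforms $f^1,\dots,f^R$ occurring in $M_w$ is bounded. This also bounds the degrees of their $p$-adic Hecke fields. Suppose that for each $i$ there is an $r_i$ with $\ord_\varpi(T_{r_i}(f^i)-\phi(r_i)-Nr_i)<j_w/R$. Then $\prod_i(T_{r_i}-T_{r_i}(f^i))$ kills $x_w$, yet acts on it modulo $\varpi^{j_w}$ by a scalar of valuation less than $j_w$. This is absurd, so (c) follows from Chebotarev's theorem. The determinants then converge too, and only finitely many characters are possible.
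\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
\emph{The case $\Sigma_0=\emptyset$.} We cancel constant terms in the manner of \cite{DDP}. For even $j\ge4$, let $\cE_j(\phi)$ be the Eisenstein series with coefficients $\sum_{\mathfrak d\mid\mathfrak a}\phi(\mathfrak d)N\mathfrak d^{j-1}$. Its constant term at infinity is $c_j(\phi)=2^{-d}L(1-j,\phi)$. Put $\cE_j^*(\phi)=\cE_j(\phi)-\cE_j(\phi)|\fl$.

The $p$-adic $L$-function of $\phi$ is analytic and not identically zero on $\ZZ_p$ \cite{DR}. So $c_w(\phi)$ is bounded, and we can fix a multiple $w_0\ge4$ of $2(p-1)$ such that $c_{w-w_0}(\phi)$ has a non-zero limit. Consider
\[
x_w=c_{w-w_0}(\phi)\,c_{w_0}(1)\,(1-N\fl^{-w_0})\,\cE^*_w(\phi)-c_w(\phi)\,(1-N\fl^{-w})\,\cE_{w-w_0}(\phi)\,\cE^*_{w_0}(1).
\]
The ad\`elic constant terms of $\cE_w(\phi)$ and of $\cE_{w-w_0}(\phi)\cE_{w_0}(1)$ are new vectors in the same induced representation, so they are proportional. Since $\phi(\fl)=1$, passing from $\cE_j$ to $\cE_j^*$ multiplies the constant term by $0$ on one of the two Bruhat cells modulo $\fl$, and by $1-N\fl^{-j}$ on the other. Hence $x_w$ is a cusp form of level $\mathfrak f\fl$.

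The Fourier coefficients of the second term of $x_w$ tend to $0$ uniformly. The first term is an ordinary eigenform times a scalar with non-zero limit, and its eigenvalues $Nr^{1-w/2}+\phi(r)Nr^{w/2}$ tend to $Nr+\phi(r)$. So Lemma~\ref{lem:approx} applies to the ordinary projection of $x_w$, after a bounded rescaling.

\emph{Adding a prime $v$.} We use the level-raising argument of \cite{Rib,Tay}. Suppose the $f_w$ have been found for a smaller set $\Sigma'$; note that $d>1$. Take the quaternion algebra ramified at $\Sigma'$ and at $d$ or $d-1$ real places, and put $i=0$ or $1$ accordingly. Let $X_U$ be its Shimura set or compact Shimura curve, of level $K_1(\mathfrak f)$ together with a fixed deep principal level at $\fl$. Let $\cL\subset\cV_w$ be the standard lattice, and put
\[
M=H^i(X_U,\cL),\qquad M_0=H^i(X_{U_0(v)},\cL).
\]
Fix a prime $r\nmid pv$ outside the level with $\phi(r)\ne1$, and let $\Omega=T_r^2-(Nr+1)^2S_r$. This operator kills functions which are invariant under $\SL_2(k_r)$, and in particular the torsion in $M$ and $M_0$. Its eigenvalue $\Omega(f_w)$ tends to $(1-\phi(r))(Nr^2-\phi(r))\ne0$.

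For any finite $p$-primary local system $\mathcal M$ coming from $U_p$, the operator $\Omega$ kills the kernel of
\[
\pr_1^*+\pr_2^*:H^i(X_U,\mathcal M)^2\to H^i(X_{U_0(v)},\mathcal M).
\]
Indeed, both entries of an element of the kernel become $\SL_2(k_v)$-invariant in the tower. If $i=0$, they are $\SL_2(k_r)$-invariant by strong approximation. If $i=1$, they vanish on $X^{(r)}$ by Theorem~\ref{thm:Ihara} and \eqref{eq:onto}. By Hochschild--Serre they then come from the group cohomology of $H^0(X^{(r)},\mathcal M)$, which $\Omega$ kills. By duality, $\Omega$ also kills the cokernel of $\mathrm{Tr}=(\pr_{1*},\pr_{2*}):M_0\to M^2$.

Work modulo torsion. Let $x\in M$ be a primitive eigenvector for $f_w$, and put $x^*=\pr_1^*x-\pr_2^*x$. If $\varpi^j$ divides $x^*$, then it divides $\Omega(f_w)^2$ by the above, so $j$ is bounded. Moreover $\mathrm{Tr}\,x^*=\lambda\cdot(x,-x)$, where $\lambda=Nv+1-T_v(f_w)\to0$. Choose $x'\in M_0$ with $\mathrm{Tr}\,x'=\Omega(x,-x)$. Then $\Omega x^*-\lambda x'$ lies in $\ker\mathrm{Tr}$, where only forms which are special at $v$ occur.

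Lemma~\ref{lem:approx} applies to the ordinary projection of this vector, after a bounded rescaling. The resulting representations have local semisimplification $\mu\eps\oplus\mu$ at the primes of $\Sigma'\cup\{v\}$, with $\mu$ unramified and $\mu^2=1$. Property (c) forces $\mu=1$ for large $w$.
\end{proof}

\section{A result of Cornut and Vatsal on CM points}\label{S:CV}

Let $C\subset\wh K^\times$ be the group of $t$ such that $t_\fq\in k_\fq^\times$ and $t/\bar t$ is everywhere a unit. Its component at $v\neq\fq$ is $K_v^\times$ if $v$ is non-split, and $k_v^\times\cO_{K,v}^\times$ if $v$ is unramified in $K$. Since $K^\times/k^\times$ is discrete and cocompact in $\wh K^\times/\wh k^\times$, the group $\cG=\wh K^\times/K^\times C$ is compact and locally isomorphic to $K_\fq^\times/k_\fq^\times$. Thus $\cG\simeq\Delta\times\Gamma$ with $\Delta$ finite. We integrate over $\cG$ using the $\ZZ[1/q]$-valued Haar measure which gives $\Gamma$ mass one.

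\begin{Lemma}\label{lem:rational}
If $t\in\wh K^\times$ has finite order in $\cG$ and $t_\fq=1$, then $t\in C$.
\end{Lemma}

\begin{proof}
Write $t^j=az$ with $a\in K^\times$ and $z\in C$. Looking at $\fq$ shows that $a\in k^\times$. Hence $(t/\bar t)^j$ is everywhere a unit, and so is $t/\bar t$.
\end{proof}

In particular, split primes are finitely decomposed in $K_\infty$. Fix representatives $t_1=1,t_2,\dots,t_r$ of $\Delta$. By the lemma, their $\fq$-components are distinct modulo $K^\times k_\fq^\times$, which is the hypothesis of the following consequence of Ratner's theorems. Let $D\supset K$ be a totally definite quaternion algebra split at $\fq$.

\begin{Th}[Cornut--Vatsal]\label{thm:CV}
Let $U\subset\wh D^\times$ be compact open. The following holds for all $g\in D_\fq^\times$ outside finitely many classes in $K^\times\backslash\wh D^\times/U$. Given $t\in\wh K^\times$ and $z_i\in tt_ig\wh D^1$ for $1\le i\le r$, there is $t'\in\wh K^\times$ with $t't_ig\in D^\times z_iU$ for all $i$.
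\end{Th}

\begin{proof}
This is \cite[Corollary~2.10]{CV}.
\end{proof}

The next proof follows Vatsal's method \cite{Vat03}. The last hypothesis removes a parity obstruction of the kind that appears in \cite{BHKO}.

\begin{Prop}\label{prop:toric}
Let $\xi:G_K\to\FF^\times$ be a character and $\Phi:D^\times\backslash\wh D^\times\to\FF$ a smooth function with $\Phi(zt)=\xi(t)^{-1}\Phi(z)$ for $t\in C$. Assume that $\Phi$ is not $\wh D^1$-invariant, and that $D_v^\times$ acts on $\Phi$ by a character for some non-split $v\ne\fq$. Then for almost all $\chi$ there is $g\in D_\fq^\times$ with
\[
\int_\cG\xi\chi(t)\,\Phi(tg)\,dt\ne0.
\]
\end{Prop}

\begin{proof}
The values of $\Phi$ and $\xi$ lie in a finite field. Choose $j\ge1$ such that every $\chi$ is conjugate over this field to $\chi^{1+q^jb}$ for all $b\in\ZZ$. Fix a character $e:\ZZ_q\to\FF^\times$ of order $q^j$. Choose $\iota\in K^\times$ with $\bar\iota=-\iota$, and identify $D_\fq$ with $M_2(\QQ_q)$ so that $\iota=\left(\begin{smallmatrix}0&1\\ \iota^2&0\end{smallmatrix}\right)$. Put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(\rho)=\diag(\rho,1)$.

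By strong approximation, $\Phi$ is not $\SL_2(\QQ_q)$-invariant, so some translate of $\Phi$ is moved by some $n(x_0)$. Under $n(q^{-j}x_0\ZZ_q)$, this translate has a non-zero eigencomponent whose character has order greater than $q^j$. Restricting to a subgroup and conjugating by a diagonal matrix, we find $g_0\in D_\fq^\times$ such that
\[
\Phi^*(z)=\int_{\ZZ_q}e(x)\,\Phi(z\,n(x)g_0)\,dx
\]
is not identically zero.

The group $k_+^\times N(\wh K^\times)$ has index two in $\wh k^\times$, and $\Nrd D_v^\times$ meets both cosets. Therefore, for every $g$ there is $t\in\wh K^\times$ such that $\Phi^*$ does not vanish identically on $tg\wh D^1$.

Suppose that $\chi$ has large order and that the integral vanishes for all $g$. The same then holds for every $\chi^{1+q^jb}$. By orthogonality, the integral over each coset of $\ker\chi^{q^j}$ vanishes. This kernel is $\Delta\times\exp(\rho\iota\ZZ_q)$ for a small $\rho$, which we choose so that $\chi(\exp(\rho\iota x))=e(x)$. As $\rho\to0$,
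\[
a(\rho)^{-1}\exp(\rho\iota x)\,a(\rho)\to n(x)\qquad\text{uniformly for }x\in\ZZ_q.
\]
Taking $g=a(\rho)g_0$, we obtain
\[
\sum_i\xi(t_i)\,\Phi^*(tt_ia(\rho))=0\qquad\text{for all }t\in\wh K^\times.
\]
Theorem~\ref{thm:CV} lets us move the first point within its $\wh D^1$-coset while fixing the others. So $\Phi^*$ is constant on $ta(\rho)\wh D^1$ for every $t$. Since $\Phi^*(zn(x))=e(-x)\Phi^*(z)$, the constant is $0$. This contradicts the previous paragraph.
\end{proof}

\section{Heegner classes and the proof of Theorem~\ref{thmB}}\label{S:Heegner}

\subsection{Choice of the data}
If $v\nmid p$ is non-split, $v\ne\fq$ and $\psi_v\neq\omega_v$, then all local classes at $v$ are unramified, so we may remove $v$ from $\Sigma$. We may also add to $\Sigma$ inert primes with $\psi_v=\omega_v=1$. We thus assume that $|\Sigma|=d$ and that $\psi_v=\omega_v$ on $\Sigma$. Write $\Sigma=\Sigma_0\sqcup\{v_0\}$. We enlarge $S_0$ to contain all non-split $v\mid p$ with $\psi_v=1$, taking the new $\lambda_v$ to be unramified.

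Choose a finite-order lift $\Psi:G_K\to\cO^\times$ of $\psi\omega^{-1}$ such that
\begin{enumerate}
\item[(i)] $\Psi_v=1$ for $v\in\Sigma$;
\item[(ii)] $\eps\Psi_v\equiv\zeta_p^{\lambda_v}\pmod{2p}$ for $v\in S_0$;
\item[(iii)] at the other non-split primes, $\Psi$ is unramified whenever $\psi\omega^{-1}$ is;
\item[(iv)] $\Psi|_{\wh k^\times}\ne1$.
\end{enumerate}
To find $\Psi$, multiply the Teichm\"uller lift by a character of order dividing $p$ which has prescribed components at finitely many primes and is otherwise ramified only at split primes. Condition (iv) is imposed at one pair of conjugate split primes. Such a character exists by Poitou--Tate duality: the split primes have density one, so an element of $K^\times$ which is a $p$-th power at almost all of them is a $p$-th power.

Put $\xi=\Psi^c$ and $\phi=\Psi^{-1}|_{\wh k^\times}$, so that $\phi\xi=\Psi^{-1}$ on $G_K$. Apply Proposition~\ref{prop:forms} with $\fl\ne\fq$ a split prime, and write $V=V(f_w)$. Let $S$ be a finite set of primes of $k$ containing $\Sigma$, $S_0$, the primes dividing $p\fq\fl$, and those where $K/k$ or $\Psi$ ramifies.

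Let $B\supset K$ be ramified at $\Sigma_0$ and at $d-1$ real places, with $\cO_{K,v}\subset M_2(\cO_v)$ for $v\notin\Sigma_0$. By \cite{Car2},
\[
\Pi=\varinjlim_U\Hom_{G_k}(H_1(X_U,\cV_w),V)
\]
is the transfer of $f_w$ to $\wh B^\times$.\footnote{For $k=\QQ$, homology with coefficients in $\cV_w$ is taken on the open curves. These have the same $H_1(X)$, because the ramification indices at the cusps become infinitely divisible by $p$.} Sending $\varphi_0\otimes\mathbf v$ to $\delta\mapsto\varphi_0(\delta\otimes\mathbf v)$ defines an equivariant map
\[
\Pi\otimes\cV_w\to\Hom_{G_k}(H_1(X),V),
\]
as in \cite{Eme}. It is non-zero by Hochschild--Serre, since $\Omega(f_w)\ne0$, and therefore injective, since its source is irreducible.

Let $C_0\subset C$ be the subgroup whose $v_0$-component is $k_{v_0}^\times\cO_{K,v_0}^\times$. Choose a non-zero $\varphi=\varphi_0\otimes\mathbf v$, spherical at $v_0$ and outside $S$, on which $C_0$ acts by $\xi^{-1}$. Here $\mathbf v$ is the vector fixed by $(K\otimes\QQ_p)^\times$, and the local components of $\varphi_0$ exist for the following reasons. At split primes we use the Kirillov model. At $v\in\Sigma_0$, both $\Pi_v$ and $\xi_v$ are trivial. At the other non-split primes, $\Pi_v$ is a principal series by Proposition~\ref{prop:forms}(b), so it contains every character of $K_v^\times$ which extends $\phi_v$.

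Let $T\subset V$ be the lattice spanned by $\varphi(H_1(X))$. By Hermite's theorem, we may pass to a subsequence along which the representations $G_k\to\GL_2(\cO)$ on these lattices converge uniformly. The limit has trace $\phi+\eps$, so it has a quotient $\cO(\gamma)$ with $\gamma\in\{\phi,\eps\}$. Thus for any $m$, and all large $w$, we have $\tr V\equiv\phi+\eps\pmod{\varpi^m}$ and a $G_k$-equivariant surjection
\begin{equation}\label{eq:quot}
T\twoheadrightarrow(\cO/\varpi^m)(\gamma).
\end{equation}
We fix a large $m$ first, then $w$, and only then let $\chi$ vary. Put $\cO'=\cO[\chi]$, which is unramified over $\cO$, and
\[
W=(\cO'/\varpi^m)(\gamma\xi\chi^{-1}).
\]

\begin{Defi}
Let $K'$ be the extension of $K(\mu_{p^m})$ cut out by $\xi$ and $\xi^c$. A prime $\ell\notin S$ of $k$ is a \emph{Kolyvagin prime} if its Frobenius in $\Gal(K'/k)$ is conjugate to $c$.
\end{Defi}

Such a prime is inert, and $\xi$, $\chi$ and $\phi$ are locally trivial at it. Both $N\ell+1$ and $a_\ell=\tr(\Fr_\ell\mid V)$ are divisible by $\varpi^m$.

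\begin{Lemma}\label{lem:Cheb}
Suppose $\chi^2$ is non-trivial on $G_{K'}$. For $i=1,2$, let $s_i\in H^1(K,\FF(\theta_i))$ be non-zero, where $\theta_i=\chi^{\pm1}$ on $G_{K'}$. Then $s_1$ and $s_2$ are both locally non-zero at infinitely many Kolyvagin primes.
\end{Lemma}

\begin{proof}
Let $K''/K'$ be cut out by $\chi$. Each $s_i$ restricts to a non-zero homomorphism on $G_{K''}$. The homomorphisms $s_i(h)$ and $s_i(chc)$ transform under $G_{K'}$ by the distinct characters $\chi^{\pm1}$ and $\chi^{\mp1}$. So their sum $h\mapsto s_i((ch)^2)$ is non-zero. Choose $h$ outside the kernels of both sums, and apply Chebotarev's theorem to $ch$.
\end{proof}

\subsection{Construction of the classes}

\begin{Prop}\label{prop:classes}
There is a constant $m_0$, independent of $m$, $w$ and $\chi$, with the following property. For almost all $\chi$, there are classes $\kappa$ and $\kappa_\ell$ in $H^1(K,W)$, where $\ell$ runs over the Kolyvagin primes, such that:
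\begin{enumerate}
\item They are unramified at every $v\nmid p\fq$ at which $V$ and $\xi$ are unramified, except for $\kappa_\ell$ at $\ell$.
\item The reduction of $\kappa$ modulo $\varpi$ is non-zero. If $\gamma=\phi$, it is locally non-zero at $v_0$.
\item $\kappa_\ell(\tau)=\pm\kappa(\Fr_\ell^2)$ for a generator $\tau$ of tame inertia at $\ell$.
\item If $\gamma=\phi$ and $v\in\Sigma_0$, or if $\gamma=\eps$ and $v\mid p$, their localizations at $v$ are killed by $\varpi^{m_0}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $g\in\GL_2(k_\fq)$ and $\varsigma\in\SL_2(k_\fq)$; they will be chosen in (2). Let $U_\fq$ be an open pro-$q$ group fixing $\varphi$. Then $\varphi$ factors through the homology of $X/U_\fq$, with the same image. By \eqref{eq:onto}, this remains true for $X^{(v)}/U_\fq$ when $v=v_0$ or $v\notin S$.

Let $Y$ be an open pro-$q$ subgroup of the norm one group of $K_\fq$. Take it so small that it fixes $gU_\fq$ and $g\varsigma U_\fq$, that $\xi$ and $\chi$ are trivial on it, and that $C\cap Y=1$ and $K^\times\cap CY=k^\times$. Let $L/K$ be the finite extension with norm group $K^\times C_0Y$. It is unramified outside $\fq$.

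For $\sigma\in G_L$, write $\sigma|_{K^{\mathrm{ab}}}=\rec(zz')$ with $z\in C_0$ and $z'\in Y$, and put $\sigma*x=\sigma(x)z^{-1}$ on $X/U_\fq$. This twisted action fixes $[g]$ and $[g\varsigma]$, and it makes $\varphi$ equivariant with values in $T(\xi)$. If $\delta$ is a path from $[g]$ to $[g\varsigma]$, then
\[
y(\sigma)=\varphi(\sigma*\delta-\delta)
\]
is a cocycle on $G_L$. It represents the Abel--Jacobi class of $[g\varsigma]-[g]$.

Let $\ell$ be a Kolyvagin prime. On $X^{(\ell)}/U_\fq$, the twisted action permutes the $N\ell+1$ points of $T_\ell[g]$ simply transitively through a cyclic group $G=\Gal(L_\ell/L)=\langle\sigma_\ell\rangle$. Here $L_\ell/K$ is abelian, and $L_\ell/L$ is totally ramified above $\ell$ and unramified elsewhere. The primes in $\Sigma_0$ split completely in $L_\ell$.

The Abel--Jacobi class $y_\ell\in H^1(L_\ell,T(\xi))$ of $[g\varsigma h_\ell]-[gh_\ell]$ has corestriction $a_\ell y$. By Shapiro's lemma, it is given by a cocycle $\mathbf y:G_L\to T(\xi)[G]$, which we choose to have augmentation exactly $a_\ell y$. The map
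\[
\partial:\sum_jx_j\sigma_\ell^j\mapsto\sum_jjx_j\bmod\varpi^m
\]
is equivariant on elements whose augmentation is divisible by $\varpi^m$. So $\partial\mathbf y$ is a cocycle. We define $\kappa$ and $\kappa_\ell$ by mapping $y$ and $\partial\mathbf y$ to $W$ via \eqref{eq:quot} and corestricting from $L$ to $K$.

\emph{Proof of (1).} By purity, no power of Frobenius has a non-zero fixed vector in $V(\xi)(-1)$. Hence $y$ and $\mathbf y$ vanish on the inertia groups in question.

\emph{Proof of (2).} Let $v=v_0$ if $\gamma=\phi$, and let $v$ be a fixed Kolyvagin prime otherwise. Let $u:H_1(X^{(v)})\to\cO/\varpi$ be induced by $\varphi$ and \eqref{eq:quot}. It is non-zero by the definition of $T$, and it satisfies $u\circ\Fr^2=u=u\circ S_v$. By Corollary~\ref{cor:Ihara} and Lemma~\ref{lem:Phi}(2), we can choose $\varsigma$ so that
\[
\Phi(z)=\Phi_u(z\varsigma-z)
\]
is not $\wh D^1$-invariant. By (S1), $D_v^\times$ acts on $\Phi$ through $\gamma\circ\Nrd$, and $C$ acts on $\Phi$ by $\xi^{-1}$.

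At a prime of $L$ above $v$, Frobenius acts in the twisted action as $S_v^{-1}\Fr^2$. Conjugating $y$ by $\rec(t)$ gives $\xi(t)$ times the class of $[tg\varsigma]-[tg]$. The primes of $L$ above $v$ are indexed by $\cG/Y$. So by (S3), the value of $\kappa\bmod\varpi$ at the Frobenius of $K_v$ is
\[
\sum_{t\in\cG/Y}\xi\chi^{-1}(t)\,\Phi(tg).
\]
For almost all $\chi$, Proposition~\ref{prop:toric} provides $g$ for which this is non-zero.

\emph{Proof of (3).} This is Kolyvagin's computation, in the form given by J.~Nekov\'a\v r \cite{Nek}. Fix a place above $\ell$, take $\tau$ with image $\sigma_\ell$, and put $x=y(\Fr^2)$. By (S1) and (S3), the divisor defining $y_\ell$ reduces to the Frobenius image of the divisor defining $y$. So $y_\ell$ is locally the unramified class with value $\Fr\,x$.

Hence $\mathbf y$ is locally the sum of the unramified cocycle with value $\Fr\,x\cdot\sum_j\sigma_\ell^j$ and the coboundary of an element of $T[G]$. Let $b$ be the augmentation of that element. Then $\partial\mathbf y(\tau)=b$, and evaluating the augmentation of $\mathbf y$ at $\Fr^2$ gives
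\[
(\Fr^2-1)b=\bigl(a_\ell-(N\ell+1)\Fr\bigr)x=-N\ell\,\Fr^{-1}(\Fr^2-1)x.
\]
The last equality uses $\Fr^2-a_\ell\Fr+N\ell=0$. By purity $\Fr^2-1$ is injective, so $b=-N\ell\,\Fr^{-1}x$. Its image in $W$ is $\gamma(c)$ times that of $x$. Since $\ell$ splits completely in $L/K$, summing over the primes above $\ell$ gives (3).

\emph{Proof of (4).} In both cases there is a local filtration $0\to T^+\to T\to T^-\to0$ with free terms of rank one. If $v\in\Sigma_0$, then $V$ is a ramified extension of $1$ by $\eps$. If $v\mid p$, then $T^-$ is an unramified twist of $\eps^{1-w/2}$, and inertia acts on $T^+$ by $\phi\eps^{w/2}$ \cite[Theorem~2]{Wil}. In each case, the eigenvalue on $T^+$ of some fixed $\sigma$ has a limit different from $\gamma(\sigma)$. So a bounded power of $\varpi$ times the map \eqref{eq:quot} factors through $T^-$.

Let $v\in\Sigma_0$. Then $H^0$ and $H^2$ of $V$ over $K_v$ vanish, so $H^1(K_v,V)=0$. As $G_{K_v}$ acts trivially on $T^-[G]$, the projections of $y$ and $\mathbf y$ vanish on the decomposition groups above $v$. This proves the first case.

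Let $v\mid p$. On an open subgroup, $y$ is the cocycle $\sigma\mapsto\varphi_0((\sigma-1)(\delta\otimes\mathbf v))$. The extension it defines therefore arises from $H^1(X_U\smallsetminus Z,\cV_w)(1)$ for a finite set $Z$. This representation is de Rham, because $\cV_w$ is a de Rham local system \cite[Theorem~1.2]{LZ} and such systems have de Rham cohomology \cite[Theorem~1.1]{DLLZ}. The same applies to $y_\ell$.

Now $H^1_g$ vanishes for an unramified twist of $\eps^{-j}$ with $j\ge1$ \cite[\S3]{BK}. So $y$ and $y_\ell$ become locally trivial in $T^-(\xi)[1/p]$, and the projections of $y$ and $\mathbf y$ vanish on $\Gal(\overline K_v/K_v^{\mathrm{ab}})$. A bounded multiple of each localization is thus inflated from the abelian group $\Gal(K_v^{\mathrm{ab}}/K_v)$. It is then killed by $\eps\xi(\sigma)-1$ for every $\sigma$ in inertia, and this is non-zero for some fixed $\sigma$.
\end{proof}

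\subsection{Kolyvagin's argument}
For $s\in H^1(K,W^*)$, where $W^*$ is the Cartier dual, the local pairings of $s$ with $\kappa$ sum to zero, and likewise for $\kappa_\ell$. If $v$ lies above $\fq$, or is a split prime above $S$, then $\chi_v$ has large order for almost all $\chi$.

\begin{Lemma}\label{lem:gamma}
We have $\gamma=\phi$.
\end{Lemma}

\begin{proof}
Suppose $\gamma=\eps$, and take $\chi$ of large order. Then $W^*$ is the reduction of $M=\cO'(\xi^{-1}\chi)$. The module $H^1(G_{K,S},M)$ is free, and it has rank at least $d$ by the Euler characteristic formula. For each of the $d-1$ primes $v\in\Sigma_0$, the module $H^1(K_v,M)$ is free of rank one. So there is a class $s$, non-zero modulo $\varpi$, which is locally trivial at $\Sigma_0$.

By Lemma~\ref{lem:Cheb}, choose a Kolyvagin prime $\ell$ at which $s$ and $\kappa$ are both non-zero modulo $\varpi$. By Proposition~\ref{prop:classes}(3), $\langle\kappa_\ell,s\rangle_\ell$ is a unit in $\cO'/\varpi^m$. We check that all the other local terms are killed by a power of $\varpi$ independent of $m$.

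Above $p$, this is Proposition~\ref{prop:classes}(4). At $\Sigma_0$, the class $s$ vanishes. Above $\fq$, and at split primes above $S$ not dividing $p$, we have $H^1(K_v,W)=0$. At the other non-split $v\nmid p$ where $\xi$ ramifies, $H^1(K_v,M)$ is finite, with exponent depending only on $\xi$. Everywhere else, both classes are unramified. For large $m$ the local terms cannot sum to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Lemma~\ref{lem:gamma}, $W^*=(\cO'/\varpi^m)(\eps\Psi\chi)$, and $G_K$ acts on $W^*[\varpi]$ by $\psi\chi$. Let $s$ be a class as in the theorem. We may assume that it has coefficients in $W^*[\varpi]$. Its pairings with $\kappa$ and $\kappa_\ell$ depend only on their reductions modulo $\varpi$. We claim that the local terms vanish at every $v\ne v_0,\ell$.

If $v\in\Sigma_0$, the localizations of $\kappa$ and $\kappa_\ell$ are homomorphisms killed by $\varpi^{m_0}$. They vanish modulo $\varpi$ because $m>m_0$.

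If $v\in S_0$, then (ii) gives $\eps\Psi_v\equiv1+(\zeta_p-1)\lambda_v$ modulo $\varpi(\zeta_p-1)$. So $\varpi^{m-1}\lambda_v$ is the coboundary of $\varpi^{m-1}/(\zeta_p-1)\in W^*$, and $s$ dies in $H^1(K_v,W^*)$.

At any other $v$, the class $s$ is unramified, so it is locally zero unless $(\psi\chi)_v=1$. For almost all $\chi$, the latter condition forces either that $v$ is not above $S$, or that $v\nmid p\fq$ is non-split with $\psi_v=1$. In both cases $\xi$ and $V$ are unramified at $v$, by (iii) and Proposition~\ref{prop:forms}(b). So Proposition~\ref{prop:classes}(1) applies, and the claim follows.

Pairing $s$ with $\kappa$ now gives $\langle\kappa,s\rangle_{v_0}=0$. The reduction of $\kappa$ spans the unramified line at $v_0$, so $s$ is unramified at $v_0$. Pairing $s$ with $\kappa_\ell$ then gives $\langle\kappa_\ell,s\rangle_\ell=0$ for every Kolyvagin prime $\ell$. By Proposition~\ref{prop:classes}(3) and Lemma~\ref{lem:Cheb}, $s=0$.
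\end{proof}

\section{Consequences for class groups}\label{S:class}

Write $G_n=\Gal(F_n/K)=P\times\Delta_n$, where $P$ is the Sylow $p$-subgroup. Let $R$ be the ring of integers of $\QQ_p^{\mathrm{ur}}$. Then
\[
A_n\otimes R=\bigoplus_\theta A(\theta),
\]
where $\theta$ runs over the characters of $\Delta_n$. Since $p\ne q$, the module $A(\theta)$ does not depend on $n$. We write $\theta=\psi\chi$ with $\psi$ a character of $\Delta_0$.

Let $M$ be a $p$-primary $R[G_n]$-module on which $\Delta_n$ acts by $\theta\ne1$. Then $H^i(G_n,M)=0$ for all $i$, so class field theory gives
\begin{equation}\label{eq:CFT}
\Hom_{G_n}(A_n,M)=\{s\in H^1(K,M): s\text{ is unramified over }F_n\}.
\end{equation}
At a prime $v$, such a class is inflated from the abelian group $\Gal(F_{n,v}^{\mathrm{ur}}/K_v)$. It is therefore killed by $\sigma-1$ for all $\sigma\in G_{K_v}$.

\begin{Lemma}\label{lem:gens}
For almost all $\chi$, the minimal number of generators of $A(\psi\chi)$ over $R[P]$ is bounded. If no prime in $\cR$ divides $p$, it equals $\max(r_\psi-d,0)$.
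\end{Lemma}

\begin{proof}
This number is the dimension of \eqref{eq:CFT} for $M=\FF(\theta)$. The local condition at $v$ is the unramified one unless $p$ divides the ramification index and $\theta_v=1$. For almost all $\chi$, this leaves exactly the $r_\psi$ primes of $\cR$ with $\psi_v=1$. Theorem~\ref{thmB} with $\Sigma=S_0=\emptyset$ gives the first assertion.

If these primes do not divide $p$, the local condition at each of them is all of $H^1(K_v,\FF)$, in which the unramified classes have codimension one. Applying Theorem~\ref{thmB} with $\Sigma$ equal to any $\min(r_\psi,d)$ of them shows that the dimension is at most $\max(r_\psi-d,0)$. It is at least $r_\psi-d$ by the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW}, in which each of these primes contributes $+1$ and each complex place contributes $-1$.
\end{proof}

\begin{Lemma}\label{lem:exp}
For almost all $\chi$, the module $A(\psi\chi)$ is killed by $|P|^2$. If $|P|=p$, it is killed by $p$ and $P$ acts trivially on it.
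\end{Lemma}

\begin{proof}
Extend $\theta$ to a character $\Theta$ of $G_n$. Let $R'=R[\Theta]$ and $M=(R'[1/p]/R')(\Theta)$. We first show that a class $s'\in H^1(K,M)$ vanishes if it is locally trivial wherever $\Theta_v\ne1$ and unramified wherever $\Theta_v=1$.

We may assume that $s'$ is killed by the maximal ideal of $R'$, so that it comes from $\bar s\in H^1(K,\FF(\theta))$. If $\theta_v\ne1$, then $\bar s$ is locally zero. If $\Theta_v=1$, it is unramified. Otherwise $\Theta_v=\zeta^{j}$, where $\zeta$ has $p$-power order and generates the image, and $\bar s$ is locally a multiple of $\lambda_v=j\bmod p$. For almost all $\chi$, this $\lambda_v$ is unramified except at finitely many fixed non-split primes other than $\fq$, where it does not depend on $\chi$. So $\bar s=0$ by Theorem~\ref{thmB}.

If $s$ lies in \eqref{eq:CFT}, then $s'=|P|s$ is such a class. Hence $|P|$ kills the $\Theta$-coinvariants of $A(\theta)\otimes R'$, and so $|P|\sum_{\sigma\in P}\Theta(\sigma)^{-1}\sigma$ kills $A(\theta)\otimes R'$. Summing over all extensions $\Theta$ gives the first assertion.

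Suppose $|P|=p$. Lemma~\ref{lem:gens}, applied to $F^P$, shows that the norm element of $P$ kills $A(\theta)$. So for $\Theta$ non-trivial on $P$, the group $A(\theta)$ is an $R[\zeta_p]$-module with dual \eqref{eq:CFT}. Now $\Theta_v=1$ implies that the ramification index at $v$ is prime to $p$. We may therefore take $s'=(\zeta_p-1)s$ above, which shows that $\zeta_p-1$ kills $A(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $N$ such that Lemmas~\ref{lem:gens} and~\ref{lem:exp} apply to every $\theta$ which does not factor through $\Delta_N$. For $n\ge N$, we have $A_n\simeq A_N\oplus A_n'$, where $A_n'\otimes R$ is the sum of the $A(\psi\chi)$ over all characters $\psi$ of $\Delta_0$ and $q^n-q^N$ choices of $\chi$.

Each of these summands has bounded exponent and a bounded number of generators, which proves (1). In the situation of (2), they all vanish if $|\cR|\le d$. If $|\cR|>d$, those with $\psi=1$ have length at least $|\cR|-d$. In the situation of (3), $A(\psi\chi)$ is an $\FF$-vector space of dimension $\max(r_\psi-d,0)$.
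\end{proof}

\begin{rem}\label{rem:wild}
The criterion in Theorem~\ref{thmA}(2) can fail if $\cR$ contains a prime above $p$. Take $K=\QQ(\mu_3)$, $p=3$ and $v\mid3$. The Hilbert symbol $(x,y^c)$ is a non-degenerate symmetric form on the four-dimensional space $H^1(K_v,\FF)\simeq K_v^\times\otimes\FF$. For $\chi\ne1$, the classes in $H^1(K,\FF(\chi))$ unramified outside $v$ have Lagrangian image in it, by Poitou--Tate duality.

The unramified class spans one Lagrangian together with $\zeta_3$, and another together with $7$. These meet in a line, so they belong to opposite families, and the image above meets one of them non-trivially. By \eqref{eq:CFT}, the $3$-class number is unbounded in the tower over at least one of $K(\sqrt[3]{\zeta_3})$ and $K(\sqrt[3]{7})$. For both fields, $|\cR|=d=1$.
\end{rem}

\end{document}
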